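\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\G{{\mathcal G}}
\def\K{{\mathcal K}}
\def\PP{{\mathbb P}}
\def\la{\lambda}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\def\PSL{\mathrm{PSL}}

\begin{document}
\title[Rigidity and local discreteness in codimension one]
{Differentiable rigidity and local discreteness in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a minimal, transversely oriented codimension-one foliation of a
closed manifold, of class $C^r$ with $r\geq 3$. Suppose that $\F$ has nontrivial
holonomy and that its leaves have finitely many ends. We show that either every
topological conjugacy from $\F$ to a $C^r$ foliation is transversely $C^r$, or
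$\F$ has the holonomy pseudogroup of a weak foliation of an algebraic Anosov flow
on a compact quotient of $\widetilde{\PSL}_2(\re)$. The second alternative also
holds whenever the holonomy is locally discrete. Finally we prove that a finitely
generated, locally discrete group of $C^r$ circle diffeomorphisms is either
virtually free or $C^r$-conjugate to a cocompact lattice in a finite cover of
$\PSL_2(\re)$. This had been conjectured for real analytic groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold and let $\F$ be a transversely oriented
codimension-one foliation of $M$ of class $C^r$. Throughout, $r$ is an integer
$\geq 3$, $\infty$ or $\omega$. We ask to what extent the topology of $\F$
determines its transverse differentiable structure.

For the weak foliations of Anosov flows the answer is due to E. Ghys
\cite{Ghy1,Ghy2}. The weak stable foliations of the hyperbolic metrics on a
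closed surface are all topologically conjugate, their transverse differentiable
structures are parametrized by Teichm\"uller space, and there are no other smooth
structures. These facts give rise to the quasi-fuchsian flows, and they are the
basis of G.P. Paternain's description \cite{P} of the Anosov thermostats with
$C^{1,1}$ weak foliations. Here we discard the flow, together with any hypothesis
of hyperbolicity or on the dimension of $M$. It turns out that among minimal
foliations with holonomy whose leaves have finitely many ends, Teichm\"uller
theory is the {\it only} source of flexibility.

Let $\tilde G$ be the universal cover of $\PSL_2(\re)$. It acts on the universal
cover $\tilde\PP$ of the real projective line $\PP$. We call $\F$
{\it Fuchsian} if there are a cocompact lattice $\Lambda\subset\tilde G$ and a
transverse interval which meets every leaf and can be identified, by a $C^r$
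diffeomorphism, with an interval of $\tilde\PP$ in such a way that the holonomy
maps become precisely the restrictions of the elements of $\Lambda$. In other
words, $\F$ has the same holonomy pseudogroup as the weak stable foliation of the
algebraic Anosov flow on $\Lambda\backslash\tilde G$. Recall that $\F$ is
{\it minimal} if all its leaves are dense.

\medskip

\noindent{\bf Theorem A.} {\it Let $\F$ be minimal with nontrivial holonomy and
let $\Phi$ be a homeomorphism which takes $\F$ to a $C^r$ foliation $\hat\F$.
Then at least one of the following holds:
\begin{enumerate}
\item $\Phi$ is transversely a $C^r$ diffeomorphism;
\item $\F$ and $\hat\F$ are Fuchsian;
\item uncountably many leaves of $\F$ have infinitely many ends. If $r=\omega$,
all but countably many do.
\end{enumerate}}

\medskip

\noindent{\bf Corollary 1.} {\it Let $\F$ be minimal with nontrivial holonomy and
suppose that its leaves have finitely many ends. If $\F$ is Fuchsian, so is every
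$C^r$ foliation topologically conjugate to it. Otherwise, every topological
conjugacy from $\F$ to a $C^r$ foliation is transversely $C^r$.}

\medskip

The first assertion contains, for $r\geq3$, the rigidity theorem of Ghys recalled
above. The second was known for conjugacies which are already $C^1$, by Ghys and
T. Tsuboi \cite{GT}.

Behind Theorem A there is a classification. A pseudogroup is {\it locally
discrete} if any sequence of its elements which converges to the identity in the
$C^1$ topology on an open interval is eventually equal to the identity on each
compact subinterval.

\medskip

\noindent{\bf Theorem B.} {\it Let $\F$ be minimal with nontrivial holonomy and
suppose that its holonomy pseudogroup is locally discrete. Then either $\F$ is
Fuchsian or all but countably many leaves have infinitely many ends.}

\medskip

For groups we can say more. A subgroup of $\Diff^r_+(S^1)$ is called locally
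discrete if no sequence of nontrivial elements converges to the identity in the
$C^1$ topology on an open interval.

\medskip

\noindent{\bf Theorem C.} {\it Let $\Gamma\subset\Diff^r_+(S^1)$ be finitely
generated and locally discrete. Then either $\Gamma$ is virtually free or it is
$C^r$-conjugate to a cocompact lattice in a finite cover of $\PSL_2(\re)$, acting
on the corresponding cover of $\PP$.}

\medskip

For $r=\omega$ this is the dichotomy conjectured by S. Alvarez, D. Filimonov,
V. Kleptsyn, D. Malicet, C. Meni\~no, A. Navas and M. Triestino \cite{A+}.
Several analytic cases had been treated: groups with an exceptional minimal set
by Ghys \cite{Ghy3}, expanding groups by B. Deroin \cite{D}, groups with
infinitely many ends in \cite{A+} following \cite{DKN}, and one-ended finitely
presented groups with bounded torsion by Filimonov and Kleptsyn \cite{FK}. The
remaining one-ended groups are the ``missing piece'' of \cite{A+}. Our proof uses
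none of these results and does not need analyticity. Analytic virtually free
groups are described in detail in \cite{A++}. The proof also gives:

\medskip

\noindent{\bf Corollary 2.} {\it Let $\Gamma\subset\Diff^\omega_+(S^1)$ be
finitely generated and minimal. Suppose that $\Gamma$ is not abelian, not
virtually free and not virtually a closed surface group. Then every homeomorphism
which conjugates $\Gamma$ into $\Diff^\omega_+(S^1)$ is analytic.}

\medskip

Earlier results of this type, due to J. Rebelo \cite{R} and to A. Eskif and
Rebelo \cite{ER}, assume that the action is locally non-discrete.

Let us outline the argument. Discreteness implies that, up to jets at a point,
only $O(1/\rho)$ holonomy maps of bounded distortion shrink a given interval to
length about $\rho$. Follow a simple path in a leaf along which the interval
stays very short. Each step changes the Schwarzian derivative by $O(\rho^2)$, so
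the total change is small, {\it however long the path}. Hence control of
distortion can be lost only in the way it is lost for M\"obius maps, through the
motion of a pole. If this never happens we can cut the leaf along a compact set.
If it does happen, the bound $O(1/\rho)$ is so nearly attained that a single
non-projective holonomy map would create more elements than it allows.

Some of the ingredients have a history. Ends of groups were combined with sums of
derivatives in \cite{DKN,FK,A+}, and the Schwarzian derivative is used in
\cite{Ghy2,FK,A+} to produce projective structures. The rescaling in Lemma
\ref{weak} goes back to I. Nakai \cite{N} and Rebelo \cite{R}. Lemma \ref{kraft}
is a variant of Kraft's inequality for prefix codes. The joint use of the Euler
class and Stallings' theorem in Lemma \ref{vfree} is suggested by \cite{Ghy3}.

\section{Preliminaries}

Let $T$ and $\hat T$ be two bounded open intervals or two circles, and let
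$h:T\to\hat T$ be an orientation preserving homeomorphism. Let $\Gamma$ be a
countably generated pseudogroup of orientation preserving local $C^r$
diffeomorphisms of $T$ such that $\hat g:=hgh^{-1}$ is $C^r$ for all
$g\in\Gamma$. We allow $h=\id$. A property holds {\it jointly} if it holds for
the maps $g$ and for the maps $\hat g$. Note that $\Gamma$ and
$\hat\Gamma:=h\Gamma h^{-1}$ play symmetric roles. The length of an interval $J$
is $|J|$ and its interior is $J^\circ$.

The nonlinearity $Ng:=g''/g'$ and the Schwarzian derivative $Sg$ satisfy
\begin{align}
&N(gk)=(Ng\circ k)\,k'+Nk,\qquad S(gk)=(Sg\circ k)\,(k')^2+Sk,\label{chain}\\
&(Ng)'=Sg+(Ng)^2/2.\label{riccati}
\end{align}
We shall use two standard consequences of the chain rule. First, let
$g_n=s_n\cdots s_1$, where the $Ns_i$ are uniformly bounded. The oscillation of
$\log g_n'$ on $J$ is at most a constant times $\sum_{i<n}|g_iJ|$, and if these
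sums are bounded then $Ng_n$ is bounded on $J$. Second, suppose that $Ng$ and
$Nk$ are bounded and that $k^{-1}g$ is defined on a fixed interval. Then
$N(k^{-1}g)$ is bounded there, so a sequence of such maps which tends uniformly
to the identity does so in $C^1$.

\subsection{Graphs of orbits}\label{graphs}
We shall be given a relatively compact open set $T_0\subset T$, a finite
symmetric set $\G\subset\Gamma$, and sets $I_s\subset T_0$ with
$sI_s=I_{s^{-1}}$ for $s\in\G$. For some $\delta_0>0$, each $s$ is defined on the
closed $\delta_0$-neighbourhood of $I_s$. We fix a compact set $T_1\subset T$
containing $T_0$, these neighbourhoods and their images. Joining $y$ to $sy$ for
$y\in I_s$ turns $T_0$ into a graph, and the {\it graph of $x$} is the component
which contains $x$.

For a group acting on the circle we take $I_s=T_0=T$. If $x$ has trivial
stabilizer, its graph is a Cayley graph of the group generated by $\G$. For a
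minimal foliation of a closed manifold, $T$ may be any transverse interval and
$T_0$ any relatively compact open subinterval. Since the holonomy pseudogroup is
compactly generated \cite{Hae}, we may choose $\G$ so that the graph of $x$
consists of the points of its orbit in $T_0$ and is quasi-isometric to its leaf.
In particular the graph and the leaf have the same number of ends.

We say that $x$ has {\it trivial linear holonomy} if $g'(x)=1$ whenever $gx=x$.
This excludes only countably many points.

\subsection{Hyperbolic points}
A point is {\it hyperbolic} if some element of $\Gamma$ fixes it with derivative
jointly less than $1$. By the theorems of Koenigs and Sternberg (see
\cite[Section 3.6]{Nav}), such an element is jointly linear in suitable $C^r$
coordinates. A {\it Schottky pair} consists of $a_1,a_2\in\Gamma$ which map a
compact interval $J$ onto disjoint subintervals of $J^\circ$, with derivatives
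jointly less than $1$. We denote its attractor, a Cantor set, by $Q$.

\begin{Lemma}\label{schottky}
Suppose that $g\in\Gamma$ fixes an endpoint $z$ of a compact interval $J$, that
$g^nJ$ shrinks to $z$, and that the orbit of $z$ meets $J^\circ$. Then there is a
Schottky pair on $J$. In particular there is one if $\Gamma$ is minimal and has
nontrivial holonomy.
\end{Lemma}

\begin{proof}
Let $kz\in J^\circ$. For large $n$ the maps $c_1=g^n$ and $c_2=kg^n$ send $J$ to
disjoint subintervals, and $b_i=c_2c_i$ send it into $J^\circ$. The $2^n$ images
of $J$ under the words of length $n$ in $b_1,b_2$ are disjoint. Hence for a
random sequence of indices, $w_n=b_{i_n}\cdots b_{i_1}$ almost surely satisfies
$\sum_n(|w_nJ|+|hw_nJ|)<\infty$. Then $w_n'\to0$ jointly and uniformly on $J$,
and we take $a_i=w_nb_i$ with $n$ large.

If the holonomy is nontrivial, some $g$ has a fixed point $z$ which is an
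endpoint of an interval without fixed points, and the above applies to $g$ or
$g^{-1}$.
\end{proof}

\subsection{Discrete points}
We call $x\in T$ {\it discrete} if, whenever $e_j\in\Gamma$ tends to the identity
jointly in $C^1$ on a neighbourhood of $x$, the point $x$ is a non-isolated fixed
point of $e_j$ for all large $j$. The set of discrete points is invariant, and it
is all of $T$ if $\Gamma$ is locally discrete. By the {\it jet} of $g$ at $x$ we
mean the pair formed by the $3$-jets of $g$ at $x$ and of $\hat g$ at $hx$. At a
non-isolated fixed point this is the jet of the identity.

\begin{Lemma}\label{weak}
Suppose that $\Gamma$ is minimal, that it has a Schottky pair, and that $h$ is
not a $C^r$ diffeomorphism. Then every point of $Q$ is discrete.
\end{Lemma}

\begin{proof}
We first show that if $e_j\to\id$ jointly in $C^1$ near a hyperbolic point $q$,
then $e_jq=q$ for large $j$. Use coordinates centred at $q$ and $hq$ in which a
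contraction $f\in\Gamma$ reads $f(t)=\la t$ and $\hat f(t)=\hat\la t$. Extend $h$
to $\re$ by $h(\la t)=\hat\la h(t)$. If $e_j(0)\neq0$ infinitely often, then
along a subsequence there are $m_j\to\infty$ with
$\la^{-m_j}e_j(0)\to\tau\neq0$. The maps $f^{-m_j}e_jf^{m_j}$ converge to the
translation by $\tau$, and their conjugates by $h$ converge to the translation by
$h(\tau)$. Thus $h(t+\tau)=h(t)+h(\tau)$ for all $t$. The numbers $\tau$ with
this property form a closed subgroup of $\re$ which is stable under
multiplication by $\la$. Hence $h$ is linear in these coordinates. By minimality
it is a $C^r$ diffeomorphism everywhere, contrary to our hypothesis.

Now let $x\in Q$, so that $x\in w_nJ$ for a sequence of words
$w_n=a_{i_1}\cdots a_{i_n}$. These have jointly bounded nonlinearity. Let
$q_1,q_2$ be the fixed points of $a_1,a_2$ and let $e_j\to\id$ jointly in $C^1$
on a neighbourhood of $w_{n_0}J$. It is enough to show that for large $j$ the map
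$e_j$ fixes $w_nq_1$ and $w_nq_2$ for all $n\geq n_0$.

If not, let $n_j$ be the least $n$ for which this fails. By the first paragraph
$n_j>n_0$ for large $j$. Put $v_j=w_{n_j-1}$. Since $e_j$ fixes $v_jq_1$, it moves
the points of $v_jJ$ by $o(|v_jJ|)$. Hence $v_j^{-1}e_jv_j\to\id$ locally
uniformly in $J^\circ$. The convergence is jointly $C^1$, because $e_j'\to1$ and
the $\log v_j'$ are equicontinuous, jointly. So for large $j$ these maps fix the
four hyperbolic points $a_iq_k$, which contradicts the choice of $n_j$.
\end{proof}

From now until the end of Section 4 we make the following assumptions. There is a
discrete hyperbolic point, which we call $0$, and $h(0)=0$. The coordinates are
such that some $f\in\G$ satisfies $f(t)=\la t$ and $\hat f(t)=\hat\la t$ near
$0$, with $\la,\hat\la<1$. We fix a compact interval $I\subset I_f$ in this
neighbourhood, with $0\in I^\circ$ and $|I|,|hI|\leq1$. Finally, the graph of $0$
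contains a point of $I^\circ\setminus\{0\}$. (On the circle we extend the
linearizing coordinates to global $C^3$ coordinates.)

Let $\B_R$ be the set of $g\in\Gamma$ defined on $I$ for which $|Ng|\leq R$ on
$I$ and $|N\hat g|\leq R$ on $hI$. For these maps $g'$ is comparable to $|gI|$
and $\hat g'$ is comparable to $|hgI|$.

\begin{Lemma}\label{count}
Let $x\in I^\circ$ be discrete and let $R\geq1$. There is a constant $C$ such
that:
\begin{enumerate}
\item for every interval $L$, the $g\in\B_R$ with $gI\subset L$ and
$|gI|\geq|L|/R$ have at most $C$ distinct jets at $x$;
\item for every $\rho>0$, the $g\in\B_R$ with $\rho\leq|gI|\leq2\rho$ have at
most $C/\rho$ distinct jets at $x$.
\end{enumerate}
The same holds with $hgI$ in place of $gI$.
\end{Lemma}

\begin{proof}
After rescaling $L$ to unit length, the maps in (1) lie in a fixed $C^1$-compact
set of embeddings of $I$. If (1) fails we therefore find pairs $g_j,k_j$ with
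distinct jets at $x$ such that $e_j=k_j^{-1}g_j\to\id$ near $x$. The $\hat e_j$
also tend uniformly to the identity, so the convergence is jointly $C^1$. Then
$e_j$ has trivial jet at $x$ for large $j$, which is a contradiction. We obtain
(2) by applying (1), with a larger $R$, to $O(1/\rho)$ intervals of length
$4\rho$.
\end{proof}

\section{Ends and the Schwarzian derivative}

A {\it chain} on an interval $V$ is a finite sequence $g_0,\dots,g_l\in\Gamma$ of
maps defined on $V$ such that $g_i=s_ig_{i-1}$, where $s_i\in\G$ and $g_{i-1}V$
lies within $\delta_0/2$ of $I_{s_i}$. By (\ref{chain}),
\begin{equation}\label{step}
|Ng_i-Ng_{i-1}|\leq Cg_{i-1}',\qquad |Sg_i-Sg_{i-1}|\leq C(g_{i-1}')^2,
\end{equation}
and likewise for the $\hat g_i$. We say that $\Gamma$ is {\it sweeping} if for
every $\eta>0$ there is a chain on $I$ of distinct elements of $\B_2$ such that
\[|g_iI|,\ |hg_iI|,\ |Sg_i|,\ |S\hat g_i|\leq\eta\quad\mbox{for all $i$,}\]
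\[Ng_0=0\quad\mbox{and}\quad|Ng_l|\geq1/3\quad\mbox{on $I$.}\]

\begin{Proposition}\label{ends}
Let $x\in I^\circ$ be a discrete point with trivial linear holonomy. If its graph
has finitely many ends, then $\Gamma$ or $\hat\Gamma$ is sweeping.
\end{Proposition}

\begin{proof}
Suppose that neither is sweeping, and let $y\in I^\circ$ be a vertex of the graph
of $x$. Note that $y\neq0$. Give the vertex $gy$ the weight $g'(y)$, which is
well defined. Let $C_n$ be the component of $f^ny$ in the subgraph spanned by the
vertices of weight at most $\la^n$. It contains $f^my$ for all $m\geq n$. A simple
path in $C_n$ starting at $f^ny$ determines germs $g_0=f^n$ and $g_i=s_ig_{i-1}$
at $y$. We claim that for large $n$, along every such path, all the $g_i$ are
defined on $I$ and belong to $\B_1$.

Suppose that $g_0,\dots,g_{l-1}\in\B_1$. For $i<l$ we have $|g_iI|\leq3\la^n$,
and so $|hg_iI|\leq\rho_n$ for a sequence $\rho_n\to0$. For large $n$ it follows
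that $g_l$ is defined on $I$ and, by (\ref{step}), lies in $\B_{1+o(1)}$. The
points $g_iy$ are distinct. Summing Lemma \ref{count}(2) over dyadic values of
$\rho$ we get
\[\sum_{i<l}|g_iI|^2\leq C\la^n,\qquad\sum_{i<l}|hg_iI|^2\leq C\rho_n,\]
with $C$ independent of $n$ and of the path. By (\ref{step}), $Sg_i$ and
$S\hat g_i$ are $o(1)$ as $n\to\infty$, uniformly in $i\leq l$. If
$g_l\notin\B_1$, one of $|Ng_l|$ and $|N\hat g_l|$ exceeds $1$ somewhere. By
(\ref{riccati}) its derivative is at most $1/2+o(1)$ in absolute value, so it
exceeds $1/3$ everywhere. If this happened for infinitely many $n$, then $\Gamma$
or $\hat\Gamma$ would be sweeping. This proves the claim.

A vertex of $C_n$ with a neighbour outside $C_n$ has weight comparable to
$\la^n$. By the claim and Lemma \ref{count} there are finitely many such
vertices. Hence any ray which defines the same end as the ray $(f^my)_{m\geq0}$
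eventually stays in $C_n$. In particular:
\begin{equation}\label{tail}
\mbox{all far enough vertices of such a ray have the form $gy$ with $g\in\B_1$.}
\end{equation}

Now let $y$ and $z=ky$ be two vertices in $I^\circ$, put $\mu=k'(y)$, and suppose
that $(f^my)$ and $(f^mz)$ define the same end. We show that $z=\mu y$. Apply
(\ref{tail}) with $f^my$ in place of $y$. We obtain a large $j$ and $g\in\B_1$
with $g(\la^my)=\la^jz$, and necessarily $g'(\la^my)=\la^{j-m}\mu$. For a large
constant $m_0$, the map $e_m=f^{m+m_0-j}g$ sends $I$ into $I$ and belongs to
$\B_1$. Its derivative at $\la^my$ is $\la^{m_0}\mu$, and
\[e_m(0)=\la^{m+m_0}(z-\mu y)+O(\la^{2m}).\]
By Lemma \ref{count} at the point $0$, the $e_m(0)$ take finitely many values.
Thus $z=\mu y$.

We have shown that the end of the ray $(f^mgx)_m$ determines the number
$g(x)/g'(x)$. Choose a word $b$ in $\G$ with $b(0)\in I^\circ\setminus\{0\}$. For
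$g=bf^n$ this number tends to infinity in absolute value. So the graph has
infinitely many ends.
\end{proof}

Let $\A$ be the set of $a\in\B_3$ with $aI\subset I$ which jointly satisfy
$a'\leq1/2$ and $|Sa|\leq1$. Let $\A^*$ be the set of products of elements of
$\A$, including the identity. By (\ref{chain}), every $w\in\A^*$ lies in $\B_6$
and jointly satisfies $|Sw|\leq2$. We say that $a,b\in\A$ are {\it separated at}
$y$ if $wa$ and $\tilde wb$ have distinct jets at $y$ for all
$w,\tilde w\in\A^*$.

\begin{Lemma}\label{kraft}
It is impossible to cover $I$ by relatively open sets $U$, each with a finite
family $\A_U\subset\A$, in such a way that at every $y\in U$ the elements of
$\A_U$ are pairwise separated and $\sum_{a\in\A_U}a'(y)>2$.
\end{Lemma}

\begin{proof}
We may assume that the cover is finite. Starting from the identity, replace each
word $w$ by the words $aw$ with $a\in\A_U$, where $U$ is a set of the cover
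containing $w(0)$. After $j$ steps we have elements $w\in\B_6$ with distinct jets
at $0$, such that $\sum w'(0)\geq2^j$ and $w'(0)\geq c^j$ for a fixed $c>0$. By
Lemma \ref{count}(2) each dyadic scale contributes a bounded amount to this sum.
So the sum is $O(j)$, which is absurd.
\end{proof}

\begin{Proposition}\label{proj}
Suppose that $\Gamma$ is minimal and sweeping. Then every $u\in\Gamma$ between
subintervals of $I^\circ$ is jointly M\"obius.
\end{Proposition}

\begin{proof}
Suppose that $Su$ or $S\hat u$ does not vanish identically. In the first case put
$\sigma g=Sg$ and $Dg=g'$. In the second put $\sigma g=S\hat g\circ h$ and
$Dg=\hat g'\circ h$. Choose a compact interval $V$ on which $\sigma u$ has no
zeros. For a germ $g$ at $y$ define an affine map of $\re^2$ by
\[L_{g,y}(p,\varsigma)=\big(Ng(y)+g'(y)\,p,\ \sigma g(y)+Dg(y)^2\varsigma\big).\]
Then $L_{gk,y}=L_{k,y}\circ L_{g,ky}$. Let $\Omega(g,y)$ be the image under
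$L_{g,y}$ of the rectangle $[-6,6]\times[-2,2]$. For $a\in\A$ it contains
$(N(wa)(y),\sigma(wa)(y))$ for all $w\in\A^*$. So elements with disjoint
rectangles are separated at $y$, and also at all nearby points.

Fix $m$ so large that for every $z\in V$ the rectangles $\Omega(f^m,z)$ and
$\Omega(f^mu,z)$ have disjoint projections to the $\varsigma$-axis. This is
possible because these projections shrink to $0$ and to $\sigma u(z)$. By
minimality there is a finite set $\K\subset\Gamma$ such that every short enough
interval in $T_1$ is mapped into $V$ by an element of $\K$.

Fix $y\in I$ and take a chain $(g_i)$ as in the definition of sweeping, with
$\eta$ small. Choose $k_i\in\K$ with $k_ig_iI\subset V$. The two maps $f^mk_ig_i$
and $f^muk_ig_i$ belong to $\A$, and their rectangles at $y$ have disjoint
projections to the $\varsigma$-axis. Hence for one of them, say $a_i$, the
rectangle misses the line $\varsigma=0$. There is a constant $C$, independent of
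$\eta$, such that $a_i'(y)\geq g_i'(y)/C$ and
\[\Omega(a_i,y)\subset P_i\times\{0<|\varsigma|\leq C\eta\},\]
where $P_i$ is the closed interval with centre $Ng_i(y)$ and radius $Cg_i'(y)$.
By (\ref{step}) we may take $C$ so large that the union of the $P_i$ is
connected, and then it has length at least $1/3$. By Vitali's covering lemma some
disjoint subfamily has total length at least $1/9$.

We have found a finite family in $\A$ with $\sum a'(y)\geq c$, where $c>0$ does
not depend on $\eta$, whose rectangles are disjoint and lie in
$\{0<|\varsigma|\leq C\eta\}$. These rectangles are compact. If we repeat the
construction with a much smaller $\eta$, the new rectangles are therefore
disjoint from the old ones. After more than $2/c$ repetitions we have a family
with disjoint rectangles and $\sum a'(y)>2$. Since $y$ was arbitrary, this
contradicts Lemma \ref{kraft}.
\end{proof}

\section{Projective pseudogroups}

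A holonomy map which is M\"obius need not remain in the pseudogroup when it is
continued analytically. We now show that in our situation it does. This section
is not needed for Theorem C.

\begin{Proposition}\label{fuchs}
Let $T$ be an interval on which $f$ is linear and let $h=\id$. Suppose that
$\Gamma$ is minimal, locally discrete and sweeping, and that it consists of
M\"obius maps. Then there is a cocompact lattice $\Lambda\subset\tilde G$ whose
restriction to a lift of $I^\circ$ to $\tilde\PP$ is the restriction of $\Gamma$
to $I^\circ$.
\end{Proposition}

The proof needs two lemmas. We use the same letter for an element of $\Gamma$
defined on an interval and for the M\"obius transformation of $\PP$ which extends
it. Its {\it pole} is $g^{-1}(\infty)$. We give $\PP$ the spherical metric and
recall an elementary fact. Let $V_0\subset T$ be a compact interval and let
$\delta>0$. Suppose that $gV_0\subset T_1$ is short and that the pole of $g$ is
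at distance at least $\delta$ from $V_0$. Then:
\begin{itemize}
\item[($*$)] the derivative of $g$ outside the $\delta$-neighbourhood of its
pole, and the derivative of $g^{-1}$ outside the $\delta$-neighbourhood of
$gV_0$, are comparable to $|gV_0|$, with constants depending only on $V_0$ and
$\delta$.
\end{itemize}

Let $W\subset\PP$ be a nondegenerate compact arc disjoint from $V_0$. A
{\it sheet on $V_0$ over $W$} is a sequence of chains on $V_0$ along which
$\max_i|g_iV_0|\to0$ and the set of poles converges to $W$ in the Hausdorff
metric. We freely discard finitely many chains of a sheet. By ($*$), consecutive
poles in a chain are $O(|g_iV_0|)$ apart. Hence, passing to subchains, we can
{\it restrict} a sheet to any subarc of $W$. If $A$ is a sheet over $W$ and
$k\in\Gamma$ maps an interval into $V_0$, then $Ak$ is a sheet on that interval
over $k^{-1}W$. The pole of $g$ is $2/Ng(0)$, so the sweeping property gives a
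sheet $A_*$ on $I$, over some arc $W_*$, with elements in $\B_2$.

For a compact arc $V$ we write $g\sim_V\tilde g$ if $gV$ and $\tilde gV$ lie in
$T$ and the restriction of $\tilde gg^{-1}$ to $gV$ belongs to $\Gamma$. This
relation is symmetric and transitive. Suppose that $V\supset V_0$ is disjoint
from $W$. Then $\max_i|g_iV|\to0$ along any sheet on $V_0$ over $W$, and
therefore all the elements of a late chain are $V$-equivalent.

\begin{Lemma}\label{unique}
Let $A$ and $A'$ be sheets on $V_0\subset I$ over the same arc $W$, and let
$V\supset V_0$ be a compact arc disjoint from $W$. Then the $n$-th chains of $A$
and $A'$ are $V$-equivalent for all large $n$.
\end{Lemma}

\begin{proof}
Suppose not. Along a subsequence, each of the two sequences of equivalence
classes is constant or injective. Thinning out once more, we may assume that no
chain of $A$ is $V$-equivalent to any chain of $A'$.

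Choose $\delta>0$ and a finite set $\K\subset\Gamma$ such that the
$2\delta$-neighbourhood of any point of $T_1$ is mapped into $V_0$ by an element
of $\K$. If $gI\subset T_1$ and $|gI|<\delta$, choose such an element $k$ for a
point of $gI$ and put $a_g=kg$. Let $D_g$ be the arc of radius $C|gI|$ about the
pole of $g$. By ($*$) we can fix $C$ so that the following holds for all elements
$g$ of the late chains of any sheet on $I$ over a subarc $W_1$ of $W_*$. The arc
$D_g$ contains $a_g^{-1}(\PP\setminus V_0)$ and the poles of the neighbours of
$g$ in the chain. Moreover $a_g^{-1}W$ has length comparable to that of $D_g$,
with uniform constants. By Vitali's lemma, every late chain contains elements
whose arcs $D_g$ are disjoint, lie in $W_1$ and have total length at least
$|W_1|/4$. We call these the {\it selected} elements.

Say that $g$ and $\tilde g$ are {\it incompatible} if there is an arc
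$V'\supset I$ such that $gV'$ and $\tilde gV'$ are intervals of length less than
$\delta$ and $g\not\sim_{V'}\tilde g$. This persists if $g$ is replaced by
$ba_g$, where $b\in\Gamma$ is a strong enough contraction defined on $V_0$. A
{\it system} is a finite collection of sheets on $I$ over subarcs of $W_*$ such
that, for any two of them, either the arcs are disjoint or every element of one
is incompatible with every element of the other. Its {\it length} is the sum of
the lengths of the arcs. For example $\{A_*\}$ is a system.

We claim that there are systems of arbitrarily large length. Given a system, do
the following for each of its sheets. Let $W_1$ be its arc and take the selected
elements $g$ of one late chain. Replace the sheet by the sheets $Aa_g$ and
$A'a_g$, which lie over $a_g^{-1}W\subset D_g$, together with its own
restrictions to disjoint closed arcs which almost fill
$W_1\setminus\bigcup_ga_g^{-1}W$. The elements of $Aa_g$ are incompatible with
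those of $A'a_g$, as the arc $a_g^{-1}V$ shows. All other new sheets coming from
$W_1$ have disjoint arcs. New sheets coming from different old ones inherit
disjointness or incompatibility. So we obtain a system. Each arc $a_g^{-1}W$ is
now counted twice, so the length has been multiplied by at least a fixed factor
greater than $1$. This proves the claim.

Take a very long system and the selected elements $g$ of one late chain in each
of its sheets. The maps $a_g$ belong to $\A$ and $\sum_ga_g'>2$ on $I$. For
$w\in\A^*$ the pole of $wa_g$ lies in $D_g$, and $wa_g\sim_{V'}g$ whenever
$V'\supset I$ and $gV'$ is an interval of length less than $\delta$. Two distinct
selected elements have disjoint arcs or are incompatible. In both cases $wa_g$
and $\tilde wa_{\tilde g}$ are distinct M\"obius maps for all
$w,\tilde w\in\A^*$. Thus the $a_g$ are pairwise separated at every point,
contrary to Lemma \ref{kraft}.
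\end{proof}

\begin{Lemma}\label{complete}
Let $m\in\Gamma$ map an open subinterval $U$ of $I$ into $I$, and let $V\supset U$
be a compact subinterval of $I$ with $mV\subset I$. Then the restriction of $m$
to $V$ belongs to $\Gamma$.
\end{Lemma}

\begin{proof}
The arcs $W_*$ and $m^{-1}W_*$ miss $V$, so they lie in a compact arc $W$ which
misses $V$. Take an element $g$ of a late chain of $A_*$ whose pole is close to
the midpoint of $W_*$. By ($*$) and minimality, $a=kg$ maps $\PP\setminus W_*$
into $U$ for a suitable $k\in\Gamma$. Then $A_*a^{-1}$ is a sheet on $V_0=aI$
over $aW_*\supset W$. Let $A$ be its restriction to $W$.

Apply Lemma \ref{unique} to $A_*$ and the restriction of $A$ to $W_*$, and then
to $A_*m$ and the restriction of $A$ to $m^{-1}W_*$. Since the elements of a late
chain of $A$ are all $V$-equivalent, we get elements $g_1,g_2$ of $A_*$ with
$g_1\sim_Vg_2m$. Therefore $m=g_2^{-1}(g_2mg_1^{-1})g_1$ belongs to $\Gamma$
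on $V$.
\end{proof}

\noindent{\it Proof of Proposition \ref{fuchs}.}
Regard $I^\circ$ as a subset of $\tilde\PP$. For an open interval
$E\subset\tilde\PP$ put $\tilde G_E=\{g\in\tilde G:g(0)\in E\}$. Consider the
open set of those $m\in\tilde G$ for which $I^\circ\cap m^{-1}I^\circ$ is not
empty, and let $\Lambda_0$ be the subset for which the restriction to this
interval belongs to $\Gamma$. By local discreteness, $\Lambda_0$ is closed and
discrete in that open set. By Lemma \ref{complete}, identifying $g$ with $mg$ for
$m\in\Lambda_0$ is an equivalence relation on $\tilde G_{I^\circ}$. Its graph is
closed, so the quotient $X$ is a connected Hausdorff manifold. It is locally
modelled on $\tilde G$ with left translations as changes of charts. The
stabilizer $B\subset\tilde G$ of $0$, which is the affine group, acts on $X$ on
the right.

The developing map $\mathrm{dev}:\tilde X\to\tilde G$ is $B$-equivariant. Write
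$\tilde G=KB$, where $K\cong\re$ covers the rotation group. Then
$\tilde X\cong\mathrm{dev}^{-1}(K)\times B$. The first factor is a connected
Hausdorff $1$-manifold immersed in $K$, hence embedded. So $\mathrm{dev}$ is a
diffeomorphism onto $\tilde G_E$ for an interval $E\supset I^\circ$. Thus
$X=\Lambda\backslash\tilde G_E$ for a discrete subgroup $\Lambda\subset\tilde G$,
and
\[\Lambda_0=\{m\in\Lambda:I^\circ\cap m^{-1}I^\circ\neq\emptyset\}.\]

It remains to see that $\Lambda$ is cocompact. Its image $\bar\Lambda$ in
$\PSL_2(\re)$ contains $f$, and hence every M\"obius map in $\Gamma$. The orbits
of $0$ and $\infty$ are infinite, so $\bar\Lambda$ has no finite orbit in $\PP$.
Let $Z$ be the centre of $\tilde G$. Commutators of elements of $\Lambda Z$ lie
in the discrete group $\Lambda$. So the identity component of the closure of
$\bar\Lambda$ is abelian. It is normalized by $\bar\Lambda$, which contains $f$
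and has no finite orbit, and therefore it is trivial. Thus $\bar\Lambda$ is a
Fuchsian group.

Fix a point $o$ of the hyperbolic plane. For the chains of $A_*$, the points
$g_i^{-1}o$ form paths with bounded steps which converge to $W_*$. Hence every
interior point of $W_*$ is a conical limit point. It follows that the limit set
is $\PP$ and, by minimality of the action on it, that every point is conical. A
Dirichlet domain cannot accumulate at a conical limit point, so $\bar\Lambda$ is
cocompact. A cocompact Fuchsian group has nonzero Euler class and does not lift
to $\tilde G$. Therefore $\Lambda\cap Z$ is nontrivial and $\Lambda$ is
cocompact.
\qed

\section{Proof of Theorems A and B}

Let $\Gamma$ be the holonomy pseudogroup of $\F$ on a small transverse interval
$T$. For Theorem B we take $h=\id$. For Theorem A we let $h$ be the map induced
by $\Phi$ on transversals, orienting $\hat T$ so that $h$ is increasing, and we
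assume that (1) fails.

By Lemma \ref{schottky} there is a Schottky pair. The points of $Q$ are discrete,
by Lemma \ref{weak} in Theorem A and by hypothesis in Theorem B. In Theorem B all
points are discrete. The same is true in Theorem A if $r=\omega$, because
discrete points are dense and an analytic map with a non-isolated fixed point is
the identity.

Put $f=a_1$. Shrink $T$ to a neighbourhood of its fixed point on which it is
jointly linear, and choose $\G$ containing $f$ as in Subsection \ref{graphs}. The
standing assumptions of Section 2 are satisfied.

Suppose that neither $\Gamma$ nor $\hat\Gamma$ is sweeping. By Proposition
\ref{ends}, the leaf through any discrete point of $I^\circ$ with trivial linear
holonomy has infinitely many ends. Every leaf meets $I^\circ$ in a nonempty
countable set and $Q\cap I^\circ$ is uncountable. This gives (3) in Theorem A and
the second alternative in Theorem B.

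Otherwise we may assume by symmetry that $\Gamma$ is sweeping. By Proposition
\ref{proj}, after conjugating by powers of $f$, all the elements of $\Gamma$ are
jointly M\"obius. If $e_j\to\id$ on an interval, the M\"obius maps $\hat e_j$
converge uniformly, hence in $C^1$. As the interval contains a discrete point,
$e_j=\id$ for large $j$. So $\Gamma$ is locally discrete, and Proposition
\ref{fuchs} shows that $\F$ is Fuchsian with a lattice $\Lambda$.

The charts $h\circ m^{-1}$ on $mI^\circ$, for $m\in\Lambda$, define a second
$\Lambda$-invariant projective structure on $\tilde\PP$. Its developing map
extends $h|_{I^\circ}$ and conjugates $\Lambda$ to a subgroup
$\hat\Lambda\subset\tilde G$. This subgroup is discrete and restricts to
$\hat\Gamma$ on $hI^\circ$. Since $\tilde G$ is contractible and
$H_3(\hat\Lambda)\cong H_3(\Lambda)\neq0$, it is cocompact. Hence $\hat\F$ is
Fuchsian as well. This proves Theorems A and B, and Corollary 1 is immediate.
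\qed

\section{Proof of Theorem C and complements}

In this section $\Gamma\subset\Diff_+^r(S^1)$ is a finitely generated group and
$h$ conjugates it into $\Diff_+^r(S^1)$. We call $\Gamma$ {\it jointly discrete}
if no sequence of nontrivial elements tends to the identity jointly in $C^1$ on
an open interval. Theorem C is the case $h=\id$ of the next result.

\begin{Theorem}\label{groups}
If $\Gamma$ is jointly discrete, then it is virtually free or $C^r$-conjugate to
a cocompact lattice in a finite cover of $\PSL_2(\re)$.
\end{Theorem}

\subsection{Two lemmas on groups}

\begin{Lemma}\label{vfree}
A finitely generated group $\Gamma$ of orientation preserving homeomorphisms of
the circle which has no finitely generated one-ended subgroup is virtually free.
\end{Lemma}

\begin{proof}
We first show that $H_2(\Gamma;{\mathbb Q})=0$. Let $\Sigma$ be a compact
connected oriented surface of genus $\gamma$ with $b\geq0$ boundary components.
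Consider a homomorphism $\pi_1\Sigma\to\Gamma$ which sends the boundary loops to
elements of finite order. Finite groups are rationally acyclic, so we can cap the
boundary and obtain a well defined class in $H_2(\Gamma;{\mathbb Q})$. These
classes span, and we show that they vanish by induction on $3\gamma+b$.

If the image is finite there is nothing to prove. Otherwise it has more than one
end. By Stallings' theorem \cite{St} it acts on a tree with finite edge
stabilizers and no global fixed point. The boundary loops have fixed points. The
usual transversality argument for an equivariant map from $\tilde\Sigma$ to the
tree (cf. \cite[Section III.2]{MS}) gives an essential, non-peripheral simple
closed curve whose image fixes an edge and so has finite order. Cutting along
this curve writes our class as a sum of classes with smaller $3\gamma+b$.

In particular the real Euler class of $\Gamma$ vanishes. So the group of lifts of
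elements of $\Gamma$ has a homomorphism to $\re$ which sends the unit translation
to $1$. This descends to a homomorphism $\Gamma\to\re/\Z$. On a finite subgroup
it agrees with the rotation number and is therefore injective. Its image is
finitely generated, so the finite subgroups of $\Gamma$ have bounded order. By
Linnell's theorem \cite{L}, such a group is the fundamental group of a finite
graph of groups with finite edge groups and finitely generated vertex groups with
at most one end. Here the vertex groups must be finite, so $\Gamma$ is virtually
free.
\end{proof}

\begin{Lemma}\label{fixed}
A finitely generated jointly discrete group $H$ with a global fixed point is
cyclic.
\end{Lemma}

\begin{proof}
Suppose that $H$ is nontrivial and identify a component of the complement of its
fixed set with $(0,1)$. The action there is faithful. Let $F$ be the pointwise
minimum of a finite symmetric set of generators. It is an increasing
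homeomorphism with $F(t)<t$. Since $F(t)-Ct^2$ is concave for large $C$, the
function $\log F'$ has bounded variation.

Choose a small $x_0$ such that $F$ is differentiable at all the points
$x_n=F^nx_0$. Choose generators with $s_nx_{n-1}=x_n$ and put
$w_n=s_n\cdots s_1$. Then $w_n\geq F^n$ and $w_n'(x_0)=(F^n)'(x_0)$. For
$J=[x_{20},x_0]$ we have $w_nJ\subset[x_{n+20},x_n]$, and these intervals have
bounded overlap. Hence the $w_n$ have jointly bounded nonlinearity on $J$.
Moreover the oscillations of $\log w_n'$ and $\log(F^n)'$ on $J$ tend to $0$ with
$x_0$, uniformly in $n$. So if $x_0$ is small enough,
\[x_{n+k}\leq w_nx_k\leq x_{n+k-1}\qquad(1\leq k\leq20).\]
Let $J'=[x_{11},x_9]$ and let $g\in H$ satisfy $F^4\leq g\leq F^{-4}$. Then
$gw_nJ'\subset w_nJ$. Thus for large $n$ the nonlinearity of $w_n^{-1}gw_n$ on
$J'$ is jointly bounded by a constant independent of $g$.

Take for $g$ the commutator of two generators. We have $g(t)-t=o(t-F(t))$ as
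$t\to0$. If all the generators are tangent to the identity at $0$, this follows
from the mean value theorem. If not, it holds because $g'(0)=1$ and $t-F(t)$ is
comparable to $t$. Hence $w_n^{-1}gw_n\to\id$ uniformly on $J'$, and so jointly
in $C^1$. Therefore $g=\id$ and $H$ is abelian.

Now $H$ commutes with $F$. The elements $g$ with $gx_0\in[x_1,x_0]$ satisfy
$F^2\leq g\leq F^{-1}$ and $gJ'\supset[x_{11},x_{10}]$. Since $g=w_n^{-1}gw_n$,
they form a jointly $C^1$-precompact family on $J'$, so there are finitely many
of them. As $H$ is torsion free, it acts freely on the orbit of $x_0$. As
$w_n[x_1,x_0]=[x_{n+1},x_n]$, this orbit is closed and discrete in $(0,1)$. Hence
$H$ is cyclic.
\end{proof}

\subsection{Proof of Theorem \ref{groups}}
By Lemma \ref{vfree} we may assume that $\Gamma$ has a finitely generated
one-ended subgroup $H$. By Lemma \ref{fixed}, $H$ has no finite orbit. So its
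minimal set $K$ is the circle or a Cantor set.

No element $g\in H$ has irrational rotation number. Indeed, if $q_n$ are the
denominators of the convergents of such a number, a theorem of M. Herman
\cite{Her,NT} gives $g^{q_n}\to\id$ jointly in $C^1$. By H\"older's theorem the
action of $H$ is therefore not free. If $K$ is a Cantor set, Sacksteder's theorem
gives an element with an attracting fixed point in $K$ (see \cite{Nav} for both
theorems). In either case Lemma \ref{schottky} provides a Schottky pair in $H$
with $Q\subset K$. Put $f=a_1$ and let $\G$ be a generating set of $H$ containing
$f$. All points are discrete for $\Gamma$, and the standing assumptions of
Section 2 hold.

The fixed set of a nontrivial element of $\Gamma$ is nowhere dense, so some
$x\in I^\circ$ has trivial stabilizer. Its graph has one end. By Proposition
\ref{ends}, $\Gamma$ or $\hat\Gamma$ is sweeping, and the chains constructed
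there lie in $H$. The next paragraph is symmetric in the two actions, so suppose
that it is $\Gamma$.

If $K$ is a Cantor set, choose a gap $J_0\subset I$ of $K$. For a sweeping chain,
$g_iJ_0$ is a gap of length at most $\eta$ and comparable to $|g_iI|$. By Lemma
\ref{count}(1) at $x$, each gap occurs a bounded number of times. Since the
lengths of the gaps are summable, $\sum_i|g_iI|\to0$ as $\eta\to0$. By
(\ref{step}) this contradicts $|Ng_l|\geq1/3$. Hence $K=S^1$. Proposition
\ref{proj} now applies to the whole of $\Gamma$. By minimality, the linearizing
coordinates of $f$ and $\hat f$ extend to $C^r$ projective structures on the
circle which are invariant under $\Gamma$ and $\hat\Gamma$.

The developing map of the first structure embeds the group of lifts of $\Gamma$
in $\tilde G$. The image of the unit translation commutes with this non-abelian
group. Non-central elements of $\tilde G$ have abelian centralizers, so this
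image is central. Thus the circle is a finite cover of $\PP$, and $\Gamma$ lies
in the corresponding cover of $\PSL_2(\re)$. Since $\hat\Gamma$ is also
projective, joint discreteness implies that $\Gamma$ is discrete. Finitely
generated Fuchsian groups which are not cocompact are virtually free, while $H$
has one end. So $\Gamma$ is cocompact.
\qed

\subsection{Proof of Corollary 2}
We may assume that the conjugacy $h$ preserves the orientation. Since $\Gamma$ is
not abelian, its action is not free, and Lemma \ref{schottky} gives a Schottky
pair. If $h$ is not analytic, Lemma \ref{weak} shows that discrete points are
dense. By analyticity $\Gamma$ is then jointly discrete. Theorem \ref{groups}
shows that it is virtually free or virtually a closed surface group.
\qed

\subsection{The hypotheses}
Alternative (3) in Theorem A cannot be omitted. Smooth expanding circle maps of
degree two are all topologically conjugate, while the multipliers of their fixed
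points can be varied, and the associated Hirsch foliations are minimal. The
assumption on the holonomy is also needed, because the conjugacy between a smooth
circle diffeomorphism and a Liouville rotation can be singular.

Theorem A is false in class $C^{1,\alpha}$ with $\alpha<1$. The weak foliations
of the geodesic flow of a surface of variable negative curvature have this
regularity and are topologically conjugate to Fuchsian ones. For $\alpha>1/2$
they are distinguished from them by the Godbillon-Vey invariant \cite{HK,P}. On
the other hand, the projective structure in Ghys' theorem exists as soon as the
weak foliation is $C^{1,1}$. Our argument uses three derivatives and leaves the
following open.

\medskip

\noindent{\bf Question.} Do Theorems A, B and C hold in class $C^2$?

\begin{thebibliography}{99}

\bibitem{A++} S. Alvarez, P.G. Barrientos, D. Filimonov, V. Kleptsyn, D. Malicet,
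C. Meni\~no, M. Triestino, {\it Ping-pong partitions and locally discrete groups
of real-analytic circle diffeomorphisms, II: Applications,} arXiv:2104.03348.

\bibitem{A+} S. Alvarez, D. Filimonov, V. Kleptsyn, D. Malicet, C. Meni\~no,
A. Navas, M. Triestino, {\it Groups with infinitely many ends acting analytically
on the circle,} J. Topol. {\bf 12} (2019).

\bibitem{D} B. Deroin, {\it Locally discrete expanding groups of analytic
diffeomorphisms of the circle,} J. Topol. {\bf 13} (2020), arXiv:1811.10298.

\bibitem{DKN} B. Deroin, V. Kleptsyn, A. Navas, {\it On the ergodic theory of
free group actions by real-analytic circle diffeomorphisms,} Invent. Math.
{\bf 212} (2018).

\bibitem{ER} A. Eskif, J.C. Rebelo, {\it Global rigidity of conjugations for
locally non-discrete subgroups of $\Diff^\omega(S^1)$,} J. Mod. Dyn. {\bf 15}
(2019), arXiv:1507.03855.

\bibitem{FK} D. Filimonov, V. Kleptsyn, {\it One-end finitely presented groups
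acting on the circle,} Nonlinearity {\bf 27} (2014).

\bibitem{Ghy3} E. Ghys, {\it Classe d'Euler et minimal exceptionnel,} Topology
{\bf 26} (1987).

\bibitem{Ghy1} E. Ghys, {\it D\'eformations de flots d'Anosov et de groupes
fuchsiens,} Ann. Inst. Fourier {\bf 42} (1992).

\bibitem{Ghy2} E. Ghys, {\it Rigidit\'e diff\'erentiable des groupes fuchsiens,}
Publ. Math. IH\'ES {\bf 78} (1993).

\bibitem{GT} E. Ghys, T. Tsuboi, {\it Diff\'erentiabilit\'e des conjugaisons
entre syst\`emes dynamiques de dimension 1,} Ann. Inst. Fourier {\bf 38} (1988).

\bibitem{Hae} A. Haefliger, {\it Foliations and compactly generated
pseudogroups,} in Foliations: Geometry and Dynamics (Warsaw, 2000), World
Scientific, 2002.

\bibitem{Her} M. Herman, {\it Sur la conjugaison diff\'erentiable des
diff\'eomorphismes du cercle \`a des rotations,} Publ. Math. IH\'ES {\bf 49}
(1979).

\bibitem{HK} S. Hurder, A. Katok, {\it Differentiability, rigidity and
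Godbillon-Vey classes for Anosov flows,} Publ. Math. IH\'ES {\bf 72} (1990).

\bibitem{L} P.A. Linnell, {\it On accessibility of groups,} J. Pure Appl. Algebra
{\bf 30} (1983).

\bibitem{MS} J.W. Morgan, P.B. Shalen, {\it Valuations, trees, and degenerations
of hyperbolic structures, I,} Ann. of Math. {\bf 120} (1984).

\bibitem{N} I. Nakai, {\it Separatrices for non solvable dynamics on
${\mathbb C},0$,} Ann. Inst. Fourier {\bf 44} (1994).

\bibitem{Nav} A. Navas, {\it Groups of circle diffeomorphisms,} University of
Chicago Press, 2011.

\bibitem{NT} A. Navas, M. Triestino, {\it On the invariant distributions of $C^2$
circle diffeomorphisms of irrational rotation number,} Math. Z. {\bf 274} (2013).

\bibitem{P} G.P. Paternain, {\it Regularity of weak foliations for thermostats,}
Nonlinearity {\bf 20} (2007).

\bibitem{R} J.C. Rebelo, {\it Ergodicity and rigidity for certain subgroups of
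$\Diff^\omega(S^1)$,} Ann. Sci. \'Ecole Norm. Sup. {\bf 32} (1999).

\bibitem{St} J. Stallings, {\it Group theory and three-dimensional manifolds,}
Yale University Press, 1971.

\end{thebibliography}

\end{document}
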